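\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dd}{\mathsf d_h}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on $\R^2$ with a smooth
nonlinearity, such as the cubic-quintic one. We prove that a sum of stable
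solitons moving away from each other is orbitally stable in $H^1$ for all
later times, for arbitrary frequencies and arbitrary distinct velocities.
Martel, Merle and Tsai proved stability when the relative speeds are large
enough. We make no assumption on internal modes, resonances or the Fermi
golden rule.

The main step is to show that, because waves diffract, the solitons exchange
almost no energy. Stability then follows from the conservation of the total
mass.
\end{abstract}

\title[Stability of planar multi-solitons]{On the stability of
multi-solitons of the planar nonlinear Schr\"odinger equation with arbitrary
distinct velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This article concerns the equation
\begin{equation}\tag{NLS}\label{nls}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=f(|u|^2)u,\qquad x\in\R^2 .
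\end{equation}
We assume that $f\in C^\infty([0,\infty),\R)$, that $f(0)=0$, and that each
derivative of $f$ grows at most polynomially. The usual models of nonlinear
optics, $f(s)=s-s^2$ and $f(s)=s/(1+s)$, are of this type. The Cauchy problem
is locally well posed in $H^1$, solutions belong to $L^4_{\rm loc}W^{1,4}$,
and they persist as long as their $H^1$ norm is bounded \cite{Caz}. With
$\cF(u)=\int_0^{|u|^2}f$, the mass and the energy
\[
\cM(u)=\int|u|^2,\qquad E(u)=\int|\nabla u|^2-\int\cF(u)
\]
are conserved.

Let $\omega>0$ and let $Q\in H^1$ be a positive solution of
$\Delta Q-\omega Q+F(Q)=0$. It is smooth, and it decays exponentially together
with its derivatives. A \emph{soliton} of velocity $v\in\R^2$ is a solution
of the form
\[
e^{i(v\cdot x/2-|v|^2t/4+\omega t+\phi)}Q(x-x_0-vt).
\]

\begin{defn}
Let $S=E+\omega\cM$, and let $\operatorname{dist}(U)$ be the $H^1$ distance
from $U$ to the set of all $e^{i\phi}Q(\cdot-x_0)$. We call $Q$ \emph{stable}
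if there is $\mu_0>0$ such that $\operatorname{dist}(U)\le\mu_0$ implies
\begin{equation}\label{H}
S(U)-S(Q)\ge\mu_0\operatorname{dist}(U)^2
-\mu_0^{-1}\big(\cM(U)-\cM(Q)\big)^2 .
\end{equation}
\end{defn}

This is the coercivity used by Weinstein \cite{We} and by Grillakis, Shatah
and Strauss \cite{GSS} to prove the orbital stability of one soliton. It holds
for a nondegenerate ground state whose mass has a positive derivative with
respect to $\omega$. For $f(s)=s-s^2$, ground states exist for
$0<\omega<3/16$. They are nondegenerate, and the derivative is positive near
both ends of this interval \cite{LRN}; see also \cite{CS,JWXZZ}.

A \emph{multi-soliton} is a solution whose difference with a sum of solitons
tends to zero in $H^1$ as $t\to+\infty$. Outside the integrable case, such
solutions were constructed by Merle \cite{Me} and by Martel and Merle
\cite{MM}. Their smoothness and uniqueness were studied by C\^ote and
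Friederich \cite{CF}. These results only need the velocities to be distinct.

The same condition suffices for the stability of a sum of solitons of the
subcritical gKdV equations \cite{MMT1}. For Schr\"odinger equations, less is
known. Martel, Merle and Tsai \cite{MMT} proved stability in $H^1$ in
dimensions one to three, for nonlinearities that are flat enough at zero,
provided that the relative speeds are large enough. Perelman \cite{Pe} and
Rodnianski, Schlag and Soffer \cite{RSS} proved asymptotic stability in
dimension at least three, for localized perturbations and under spectral
assumptions on the linearized operators. We refer to \cite{CM} for that
approach on the line, and to \cite{LT} for a survey.

The condition on the speeds has a physical origin. If $\omega_2>\omega_1$,
moving a small mass $m$ from the first soliton to the second releases the
energy $(\omega_2-\omega_1)m$, while the change of velocity only costs
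$|v_2-v_1|^2m/4$. For slow solitons the balance is favourable, and the energy
released could pay for a further transfer.

\subsection{Main results}

We remove the condition on the speeds in the plane. Let $K\ge2$, let
$Q_1,\dots,Q_K$ be stable profiles with frequencies
$\omega_1,\dots,\omega_K$, and let $v_1,\dots,v_K\in\R^2$ be distinct. We set
$\xi_j=v_j/2$ and $S_j=E+\omega_j\cM$.

\begin{thm}\label{main}
There exist $A,\kappa,\vartheta,\alpha_0>0$ with the following property. Let
$T_0>0$ and $\alpha\ge0$ satisfy $\alpha+T_0^{-\vartheta}\le\alpha_0$. Let $u$
be a solution of \eqref{nls} such that
\[
\Big\|u(T_0)-\sum_{j=1}^Ke^{i(\xi_j\cdot x+\phi_j^0)}Q_j(x-x_j^0)\Big\|_{H^1}
\le\alpha,\qquad |x_j^0-v_jT_0|\le\kappa T_0 .
\]
Then $u$ is defined on $[T_0,\infty)$, and there are $C^1$ functions
$x_j,\phi_j$ such that, for all $t\ge T_0$,
\[
\Big\|u(t)-\sum_{j=1}^Ke^{i(\xi_j\cdot x+\phi_j(t))}Q_j(x-x_j(t))\Big\|_{H^1}
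+\sum_{j=1}^K|\dot x_j(t)-v_j|\le A(\alpha+T_0^{-\vartheta}).
\]
\end{thm}

\begin{cor}
Let $\mathsf u\in C([t_0,\infty),H^1)$ be a multi-soliton with these profiles
and velocities. For every $\ep_1>0$ there are $\alpha_1>0$ and $T_0\ge t_0$
such that any solution with $\|u(t_0)-\mathsf u(t_0)\|_{H^1}\le\alpha_1$ stays
$\ep_1$-close in $H^1$ to $\mathsf u$ on $[t_0,T_0]$, and to a sum of the $K$
solitons, up to phases and translations, on $[T_0,\infty)$.
\end{cor}

Indeed, one takes $T_0$ large and uses the continuity of the flow on
$[t_0,T_0]$.

\begin{rem}
The solitons may have internal modes or threshold resonances, and we do not
assume that they are asymptotically stable. The smoothness of $f$ excludes the
pure powers $|u|^{a-1}u$ with $a<3$. The proof uses diffraction and gives
nothing in dimension one.
\end{rem}

\subsection{Outline of the proof}

\subsubsection{Reduction to a bootstrap}

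We use the standard modulation of phases and translations (see \cite{MMT}).
As long as $u(t)$ is close to a sum of distant solitons, we can write
\[
u=\sum_j\wt Q_j+\eta,\qquad
\wt Q_j=e^{i(\xi_j\cdot x+\phi_j(t))}Q_j(x-x_j(t)),
\]
with $C^1$ parameters, where $\eta$ is orthogonal to $i\wt Q_j$ and
$(\nabla-i\xi_j)\wt Q_j$ for
$\langle a,b\rangle=\operatorname{Re}\int a\bar b$. The norm $\|\eta\|_{H^1}$
is comparable to the distance from $u(t)$ to the set of such sums, and
$|\dot x_j-v_j|\les\|\eta\|_{H^1}+e^{-ct}$.

Let $\chi$ be smooth, radial and nonincreasing, with $\chi=1$ for $|y|\le1$,
$\chi=0$ for $|y|\ge2$, and $\sqrt{1-\chi^2}$ smooth. We set
\[
r(t)=t^{2/5},\quad R(t)=t^{9/10},\quad
\chi_j=\chi\Big(\frac{x-x_j(t)}{r(t)}\Big),\quad \cM_j(t)=\int\chi_j^2|u|^2 .
\]

\begin{prop}\label{boot}
There exist $A\ge1$ and $\kappa,\vartheta,\alpha_0>0$ such that the following
holds for $u$ as in Theorem \ref{main}, with
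$\ep=A(\alpha+T_0^{-\vartheta})$. If $T>T_0$ and
\begin{equation}\label{BS}
\sup_{[T_0,T]}\|\eta\|_{H^1}\le\ep,\qquad
\mathfrak m:=\sup_{[T_0,T]}\sum_j|\cM_j(t)-\cM_j(T_0)|\le\ep^2,
\end{equation}
then \eqref{BS} holds with $\ep/2$ in place of $\ep$. The constant $A$ can be
taken as large as we wish, if $\alpha_0$ is decreased accordingly.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{boot}]
Since $\|\eta(T_0)\|_{H^1}\les\alpha$, \eqref{BS} holds for $T$ close to
$T_0$. By continuity it holds on the whole forward interval of existence,
which is therefore unbounded. We enlarge $A$ to include the bound on
$\dot x_j$.
\end{proof}

\subsubsection{The method}

A functional built from localized masses and momenta, as in \cite{MMT,MM},
bounds $\|\eta\|_{H^1}^2$ by $\mathfrak m$. We do not estimate the flux of
mass directly. We show instead that the energy of each soliton \emph{in its
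own rest frame} cannot increase, up to an error $o(\ep^2)$. By \eqref{H}, no
soliton can then lose mass. Since the total mass is conserved, none can gain
any. The benefit of this choice is that a wave arriving slowly carries almost
no energy, so that only fast waves have to be followed.

We know very little about $u$ in the \emph{cores} $|x-x_j|\les r$. A virial
estimate nevertheless bounds the flux through their boundaries. As
$r^2\ll t$, a fast wave leaving one core spreads, and only a small part of it
meets another core. Outside the cores the nonlinearity is mass critical, and
each of the $\log t$ dyadic shells around a soliton could act as a lens. We
exclude this by proving that, on a space-time cell, the fast part of the
nonlinearity is superlinear in the square root of the virial dissipation.

Convex weights that are flat near the bound states go back to Graf \cite{Gr}.
Splitting a solution according to the place where it was generated is
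familiar from charge transfer models \cite{Ya,RSS}. The use of $p$-variation
norms follows Koch and Tataru \cite{KT}.

\subsubsection{Organisation of the paper}

Section \ref{s2} contains the virial estimates. Section \ref{s3} studies the
nonlinearity as a source for the free equation. Section \ref{s4} bounds the
exchange of energy and proves Proposition \ref{boot}.

\section{Localized conservation laws}\label{s2}

We assume \eqref{BS} from now on. Let
$c_0=10^{-3}\min(1,\min_{j\ne k}|v_j-v_k|)$. We use one more small parameter
$\delta$, and the order of the choices is $\ep\ll\kappa\ll\delta\ll c_0$. In
particular
\begin{equation}\label{traj}
|\dot x_j-v_j|\les\ep,\qquad |x_j(t)-v_jt|\le2\kappa t .
\end{equation}
Implicit constants never depend on $A,\alpha,T_0,T$. In this section they do
not depend on $\delta$ or $\kappa$ either. Errors $T_0^{-c}$ will occur for
finitely many absolute exponents $c>0$. We take $\vartheta\le c/3$ for all of
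them, so that these errors are at most $\ep^3$.

A \emph{block} is an interval $I_\tau=[\tau,2\tau]\cap[T_0,T]$, with
$\tau\in2^{\mathbb N}T_0$ and $\tau<T$. A quantity attached to $I_\tau$ is
\emph{negligible} if it is $O(\tau^{-n})$ for every $n$. We set
\[
\Omega(\rho)=\{x:\ |x-x_j(t)|\ge\rho\text{ for all }j\},\qquad
\ell=|\log\ep|^2\le(\log T_0)^2 .
\]
For $\rho\gtrsim\ell$ we have
$\|u(t)\|_{H^1(\Omega(\rho))}\le\|\eta(t)\|_{H^1}+\ep^3\les\ep$.

\subsection{Elementary results}

Write $\cL=i\partial_t+\Delta$ and $D=-i\nabla$, and let $P_N$,
$N\in2^{\mathbb Z}$, be the Littlewood--Paley projections. For a source $g$ on
a time interval and $1\le p\le2$, let
\[
[g]_p=\sup\Big(\sum_i\Big\|\int_{J_i}e^{-is\Delta}g(s)\,ds\Big\|_{L^2}^p
\Big)^{1/p},\qquad \|w\|_{V^p}=\|w\|_{L^\infty L^2}+[\cL w]_p .
\]
The supremum is over finite families of disjoint intervals. These norms are
invariant under translations and Galilean transformations. The quantity
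$[g]_p$ is nonincreasing in $p$, and log-convex in $1/p$ by H\"older's
inequality. We have
\begin{equation}\label{dual}
[g]_1\le\|g\|_{L^1L^2},\qquad [g]_{4/3}\les\|g\|_{L^{4/3}_{t,x}},\qquad
[\,|D|^{1/2}g]_2\les\rho^{1/2}\|g\|_{L^2_{t,x}},
\end{equation}
the last one for $g$ supported in a fixed disc of radius $\rho$. The second
and third bounds are the duals of the Strichartz estimate and of the local
smoothing estimate \cite{KPV}.

Young's inequality for Stieltjes integrals \cite{Yo} gives, for $p<2$,
\begin{equation}\label{young}
\Big|\iint_{s<t}\big(e^{i(t-s)\Delta}g'(s),g(t)\big)_{L^2}\,ds\,dt\Big|
\les\min\big([g']_p[g]_2,\ [g']_2[g]_p\big).
\end{equation}
One of the two sources may contain Dirac masses in time. In particular
$|\int\langle w,g\rangle dt|\les\|w\|_{V^p}[g]_2$. By duality, a weighted
$L^a_tL^b_x$ bound for free waves, with $a\ge2$, therefore extends to $V^p$.
We apply this to the Strichartz estimates and, one factor at a time, to
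Bourgain's bilinear estimate \cite{Bo}. For $p<2$ we get
\begin{equation}\label{stri}
\begin{gathered}
\|w\|_{L^4_{t,x}}+\|w\|_{L^3L^6}\les\|w\|_{V^p},\\
\|P_Mw\,P_Nw'\|_{L^2_{t,x}}\les\min(1,M/N)^{1/2}\|P_Mw\|_{V^p}\|P_Nw'\|_{V^p}.
\end{gathered}
\end{equation}
From now on, $p=84/43$ and $V=V^p$.

Fix $q\ge2$ so large that $W(u)=|u|+|u|^q$ satisfies
\[
|F(a)-F(b)|\les(W(a)+W(b))^2|a-b| .
\]
Then $|F|\les W^3$ and $|\cF|\les W^4$. For $b\ge4$ and
$\|w\|_{L^\infty H^1}\les1$, the inequality
$\int|w|^b\le\|w\|_{L^6}^3\|w\|_{L^{2b-6}}^{b-3}$ gives
\begin{equation}\label{pow}
\iint|w|^b\les\|w\|_V^3\,\|w\|_{L^\infty H^1}.
\end{equation}
Finally, for a cut-off $\theta(t,x)$,
\begin{equation}\label{comm}
\cL(\theta u)=-\theta F(u)+e_\theta,\qquad
e_\theta=2\nabla\theta\cdot\nabla u+(\Delta\theta+i\partial_t\theta)u .
\end{equation}

\begin{lem}\label{box}
If $\rho\ge\ell$ and $J\subset[T_0,T]$ is an interval of length at most
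$\rho$, then $\int_J\int_{\Omega(\rho)}W(u)^4\les\ep^4$.
\end{lem}

\begin{proof}
Let $\mathcal N(\rho)^4$ be the supremum of these integrals over $J$. The
function $\theta=\prod_j(1-\chi(2(x-x_j)/\rho))$ equals $1$ on $\Omega(\rho)$
and is supported in $\Omega(\rho/2)$, and $\|e_\theta\|_{L^2}\les\ep/\rho$. By
\eqref{dual} and \eqref{pow},
$\mathcal N(\rho)\les\ep+\mathcal N(\rho/2)^3$. For $\ell/2\le\rho\le\ell$,
the Sobolev inequality gives
$\mathcal N(\rho)\les\ell^{1/4}\ep\le\ep^{1/2}$. The lemma follows by
induction on the dyadic scale.
\end{proof}

We next recall the virial identity in a moving frame. Let $a$ be smooth and
equal to $c|y|+c'$ for large $|y|$. Let $X(t)\in\R^2$ and $\rho(t)>0$ be
$C^2$. Put $y=(x-X)/\rho$, $\mathsf D=\nabla-\frac i2(\dot X+\dot\rho y)$ and
\[
\cJ_a[X,\rho]=\int\nabla a(y)\cdot\big(2\operatorname{Im}\bar u\nabla u
-\dot X|u|^2\big)+\dot\rho\int(a-y\cdot\nabla a)|u|^2 .
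\]
For compactly supported $a$, this is the derivative of $\int\rho\,a(y)|u|^2$.
The local conservation of mass and momentum gives
\begin{equation}\label{vir}
\begin{split}
\frac d{dt}\cJ_a={}&\frac4\rho\int\nabla^2a(\mathsf Du,\overline{\mathsf Du})
-\frac1{\rho^3}\int\Delta^2a\,|u|^2
-\frac2\rho\int\Delta a\,\big(\bar uF(u)-\cF(u)\big)\\
&-\ddot X\cdot\int\nabla a\,|u|^2+\ddot\rho\int(a-y\cdot\nabla a)|u|^2 .
\end{split}
\end{equation}

\subsection{Coercivity up to the variation of the masses}

\begin{lem}\label{coer}
We have
\[
\sup_{[T_0,T]}\|\eta\|_{H^1}^2+\sum_j\int_{T_0}^T\frac{dt}t
\int_{\frac{c_0}{100}\le|\frac xt-v_j|\le100c_0}
\Big|\Big(\nabla-\frac{ix}{2t}\Big)u\Big|^2
\les\beta^2:=\alpha^2+\mathfrak m+\ep^3 .
\]
\end{lem}

\begin{proof}
Start from $|y|^2/4=\xi_j\cdot y-|\xi_j|^2+|y-v_j|^2/4$. In each disc
$|y-v_j|\le c_0/100$, replace the last term by a smooth radial convex function
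that is constant for $|y-v_j|\le c_0/200$. Outside a large disc, modify the
function so that it remains convex and is eventually $c|y|+c'$. Call the
result $a$, and let $\cJ=\cJ_a[0,t]$. The second derivatives of $a$, evaluated
at $x/t$, are supported in $\Omega(ct)$. By Lemma \ref{box}, the second and
third terms of \eqref{vir} have time integral $O(T_0^{-1})$. The first term is
nonnegative and controls the integral in the statement.

Next,
\[
E-\cJ=\int|(\nabla-i\nabla a)u|^2-\int\cF(u)+\int b(x/t)|u|^2 ,
\]
where $b=y\cdot\nabla a-a-|\nabla a|^2$ is bounded, and constant near each
$v_j$. Let $\chi_0=(1-\sum_j\chi_j^2)^{1/2}$. Conservation of mass gives
$\|\chi_0u\|_{L^2}^2\les\beta^2$. Hence the last integral varies by
$O(\beta^2)$. With $U_j=e^{-i\xi_j\cdot x}\chi_ju$, the first two integrals
add up to
\[
\sum_j\big(S_j(U_j)-\omega_j\cM_j\big)
+\|(\nabla-i\nabla a)(\chi_0u)\|_{L^2}^2+O(r^{-2}+\ep^4).
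\]
At time $T_0$ we have $S_j(U_j)-S_j(Q_j)=O(\beta^2)$, because
$S_j'(Q_j)=0$, and $\|\chi_0u\|_{H^1}\les\beta$. At every time,
$|\cM_j-\cM(Q_j)|\les\alpha+\ep^2$. Now \eqref{H} shows that
$\operatorname{dist}(U_j)^2$, $\|\chi_0u\|_{H^1}^2$ and the integral in the
statement are all $O(\beta^2)$. Thus $u(t)$ is within $O(\beta)$ of a sum of
solitons.
\end{proof}

\subsection{Dissipation around each soliton}

\begin{lem}\label{locvir}
Let $I\subset[T_0,T]$ be an interval. Let $\rho_0,\rho$ be functions of the
form $\lambda t^b$, $0\le b\le9/10$, such that
$100\ell\le\rho_0\le\rho\le c_0t$ on $I$. There are $C^2$ curves $X_j$, which
depend on $\rho_0$ but not on $\rho$, with
\[
|X_j-x_j|\le\rho_0/100,\qquad|\dot X_j-v_j|\les\|\eta\|_{H^1}+\ep^3 ,
\]
such that the following holds. Set $\nabla_j=\nabla-\frac i2\dot X_j$ and
\[
\cD_j(\rho)=\frac1\rho\int_{\rho/10\le|x-X_j|\le10\rho}|\nabla_ju|^2
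+\frac1{\rho^3}+\ep^2\frac{\dot\rho^2}\rho+|\ddot X_j| .
\]
Then
\begin{equation}\label{lv}
\int_I\cD_j(\rho)\,dt\les\ep^2+\int_I\Big(\frac1{\rho_0^3}
+\frac1{\rho_0}\int_{\Omega(\rho_0/30)}W(u)^4\Big)dt .
\end{equation}
\end{lem}

\begin{proof}
Both radii satisfy
$\sup_I\dot\rho+\int_I(|\ddot\rho|+\dot\rho^2/\rho)\les1$.

\emph{Step 1.} The centre. On $|X-x_j|\le\rho_0/100$, the map
\[
X\longmapsto\int(x-X)\,\chi\Big(\frac{x-X}{\rho_0}\Big)|u|^2
\]
has differential $-\cM(Q_j)\mathrm{Id}+O(\ep)$. Its value at $x_j$ is
$O(1+\ep^2\rho_0)$. It therefore has a unique zero $X_j(t)$. The map is $C^2$
in $(t,X)$, so $X_j$ is $C^2$. For $a$ equal to a component of $y\chi(y)$, we
have $\cJ_a[X_j,\rho_0]=0$. This gives the bound on $\dot X_j$. Since $a$ is
linear on $|y|\le1$, \eqref{vir} gives
\begin{equation}\label{acc}
|\ddot X_j|\les\frac1{\rho_0}\int_{\rho_0\le|x-X_j|\le2\rho_0}
\big(|\nabla_ju|^2+W(u)^4\big)+\rho_0^{-3}
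+\ep^2\Big(|\ddot\rho_0|+\frac{\dot\rho_0^2}{\rho_0}\Big).
\end{equation}

\emph{Step 2.} The virial estimate. Let $a$ be radial and convex, constant
for $|y|\le1/20$ and equal to $|y|$ for $|y|\ge20$, with a positive definite
Hessian for $1/10\le|y|\le10$. Consider
\[
\mathcal I=\cJ_a[X_j,\rho]-\cJ_a[X_j,c_0t]-(\dot\rho-c_0)\,a(0)\cM_j(T_0).
\]
For $|x-X_j|\ge20c_0t$ the integrands corresponding to the two radii
coincide, both in $\cJ_a$ and in \eqref{vir}. For each radius, \eqref{BS}
gives
\[
\int(a-y\cdot\nabla a)|u|^2=a(0)\cM_j(T_0)+O(\ep^2).
\]
Hence $\mathcal I=O(\ep^2)$. With $h=\dot X_j-X_j/t$, we also get
\begin{align*}
\frac c\rho\int_{\rho/10\le|x-X_j|\le10\rho}&|\nabla_ju|^2
\le\dot{\mathcal I}+\frac Ct\int_{c_0t/20\le|x-X_j|\le20c_0t}
\Big|\Big(\nabla-\frac{ix}{2t}\Big)u\Big|^2+\frac C{\rho^3}\\
&+\frac C\rho\int_{\Omega(\rho_0/30)}W(u)^4
+C\ep^2\Big(|\ddot X_j|+|\ddot\rho|+\frac{\dot\rho^2}\rho+\frac{|h|^2}t\Big).
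\end{align*}
Since $|h|\les1$ and $\dot h=\ddot X_j-h/t$, we have
$\int_I|h|^2/t\les1+\int_I|\ddot X_j|$. We integrate and use Lemma
\ref{coer}. For $\rho=\rho_0$, the term $\ep^2\int|\ddot X_j|$ is absorbed by
means of \eqref{acc}. This proves \eqref{lv} for $\rho_0$, and then for every
$\rho$.
\end{proof}

Let $\theta=\theta_0((x-X_j)/\rho)$, with $\nabla\theta_0$ supported in
$1/10\le|y|\le10$. Then
$e_\theta=2\nabla\theta\cdot\mathsf Du+u\Delta\theta$, so that
\begin{equation}\label{flux}
\rho\|e_\theta(t)\|_{L^2}^2\les\cD_j(\rho).
\end{equation}

\begin{prop}\label{diss}
Let $X_j$ be the curves associated with $\rho_0=r$. Uniformly in $\lambda>0$,
\[
\int_{\{t\in[T_0,T]:\ r\le\lambda R\le c_0t\}}\cD_j(\lambda R)\,dt\les\ep^2 .
\]
In particular $\int_{T_0}^T|\ddot X_j|\les\ep^2$.
\end{prop}

\begin{proof}
The domain of integration is an interval, so we only have to bound the last
term in \eqref{lv}. Fix a block and let
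$Y(\rho)=\int_{I_\tau}\int_{\Omega(\rho)}W(u)^4$. For a constant
$\rho\in[100\ell,\tau^{1/3}]$, apply Lemma \ref{locvir} with $\rho_0=\rho$.
With the corresponding curves, let $\theta=1-\sum_j\chi((x-X_j)/\rho)$. Since
$\cD_j(\rho)\ge\rho^{-3}$, \eqref{flux} and \eqref{lv} give
\[
\|e_\theta\|_{L^1(I_\tau,L^2)}\les\rho\sum_j\int_{I_\tau}\cD_j(\rho)
\les\tau\rho^{-2}+Y(\rho/30).
\]
Cut $I_\tau$ into $O(\ep^{-2}(\tau\rho^{-2}+Y(\rho/30)))$ intervals, on each
of which
\[
\|e_\theta\|_{L^1L^2}\le\ep,\qquad\iint_{\Omega(\rho/30)}W(u)^4\le\ep^2 .
\]
On each of them $\|\theta u\|_V\les\ep$. By \eqref{pow},
\[
Y(3\rho)\les\ep^2\big(\tau\rho^{-2}+Y(\rho/30)\big).
\]
We have $Y(\rho)\les\ell^2\tau\rho^{-2}$ trivially for $\rho\le300\ell$.
Since $\ep$ is small, this bound extends by induction up to
$\rho=\tau^{1/3}$. For $\rho_0=r$, the block thus contributes
$O(\ell^2\tau^{1/3-2/5})$ to the integral on the right of \eqref{lv}. The sum
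over the blocks is $O(\ep^3)$.
\end{proof}

In the rest of the article, $X_j$ denotes the curves of Proposition
\ref{diss}.

\section{The nonlinearity as a source of fast waves}\label{s3}

In this section and in Section \ref{s41}, constants may depend on $\delta$
and $\kappa$. Thus $N\gtrsim1$ includes all frequencies $N\ge\delta/10$.

\subsection{Estimates on a cell}

\begin{defn}
A \emph{cell} of size $\rho$, velocity $v$ and weight $d$ is an interval $J$
with $|J|\le\rho$, together with cut-offs $0\le\theta,\tilde\theta\le1$ such
that $\tilde\theta=1$ on the support of $\theta$. We require the following of
$\theta$, and likewise of $\tilde\theta$. It is supported in $\Omega(c\rho)$,
where $c\rho\ge\ell$, and $|\nabla\theta|\les1/\rho$. The function $e_\theta$
is supported in a disc of radius $O(\rho)$ moving with velocity $v$. Finally,
\[
\rho\|e_\theta\|_{L^2(J\times\R^2)}^2
+\inf_{t\in J}\|(\nabla-iv/2)(\theta u)\|_{L^2}^2+\rho^{-2}\les d\les1 .
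\]
\end{defn}

We write $\dd w=w(\cdot+h)-w$ and $s_0=1-1/p=41/84$.

\begin{lem}\label{cell}
Consider a cell, in the Galilean frame where $v=0$. Let $b=\theta u$ and
$g=\theta F(u)$. On $J$ we have $\|b\|_V+\|g\|_{L^{4/3}}\les1$ and
\begin{equation}\label{c1}
\|\dd b\|_V+\ep^{-2}\|\dd g\|_{L^{4/3}}\les d^{1/2}(|h|+|h|^{s_0}).
\end{equation}
Moreover, for $N\gtrsim1$,
\begin{gather}
\|W(b)P_Nw\|_{L^2_{t,x}}\les d^{1/5}N^{-2/5}\|P_Nw\|_V,\label{c2}\\
[P_Ng]_p\les d^{2/3}N^{-8/7}.\label{c3}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $Z$ be the sum of $W(u)1_{\operatorname{supp}\theta}$ and
its translate by $h$. Lemma \ref{box} gives $\|Z\|_{L^4}\les\ep$, and the
first assertion follows from \eqref{comm}. We have
\begin{equation}\label{diff}
|\dd g|\les Z^2|\dd b|+|h|\rho^{-1}Z^3 .
\end{equation}
By \eqref{dual}, $[\dd e_\theta]_1\les d^{1/2}$ and
$[\dd e_\theta]_2\les|h|^{1/2}d^{1/2}$. Hence
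$[\dd e_\theta]_p\les|h|^{s_0}d^{1/2}$. At some time of $J$ we have
$\|\dd b\|_{L^2}\les|h|d^{1/2}$. Therefore
\[
\|\dd b\|_V\les d^{1/2}(|h|+|h|^{s_0})+\ep^2\|\dd b\|_V ,
\]
and \eqref{c1} follows.

\emph{Step 2.} The kernel of $P_M$ has mean zero, so $P_Mb$ is an average of
differences $\dd b$. Thus
\begin{equation}\label{c4}
\|P_Mb\|_V\les\min\big(1,\ d^{1/2}(M^{-1}+M^{-s_0})\big).
\end{equation}
We sum the bilinear estimate \eqref{stri} over $M$, splitting the sum at
$d^{1/2}$, $1$ and $N$. This gives
$\|bP_Nw\|_{L^2}\les d^{1/4}N^{-s_0}\|P_Nw\|_V$. Next,
\[
\||b|^qP_Nw\|_{L^2}\le\|bP_Nw\|_{L^2}^{5/6}
\big(\||b|^{6q-5}\|_{L^4}\|P_Nw\|_{L^4}\big)^{1/6}.
\]
Since $5/24\ge1/5$ and $5s_0/6\ge2/5$, \eqref{pow} yields \eqref{c2}.

\emph{Step 3.} The first two steps also apply to $\tilde b=\tilde\theta u$.
As $g=\theta F(\tilde b)$, inequality \eqref{diff} holds with $\tilde b$ in
place of $b$ and with $Z=W(\tilde b)+W(\tilde b(\cdot+h))$. This $Z$ is
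bounded in $L^4$ and satisfies \eqref{c2}. We use the $L^4$ norm and
\eqref{c1} for the frequencies below $1$, and \eqref{c2} and \eqref{c4} for
the others:
\[
\|Z\,\dd\tilde b\|_{L^2}\les d^{1/2}\Big(|h|+\sum_{M\ge1}
\min(1,|h|M)M^{-4/5}\Big)\les d^{1/2}(|h|+|h|^{4/5}).
\]
Thus $\dd g=Zk$ with $\|k\|_{L^2}\les d^{1/2}(|h|+|h|^{4/5})$. The dual of
\eqref{c2} is $[P_N(Zk)]_2\les d^{1/5}N^{-2/5}\|k\|_{L^2}$. Averaging in $h$
against a kernel of scale $1/N$, we find $[P_Ng]_2\les d^{7/10}N^{-6/5}$.
Finally $[P_Ng]_p\le[P_Ng]_2^{20/21}[P_Ng]_{4/3}^{1/21}$, which gives
\eqref{c3}.
\end{proof}

\subsection{Cores, shells and the far region}

For dyadic $\lambda$, let $\psi_{k,\lambda}=\chi((x-X_k)/(\lambda R))$. Fix a
block $I_\tau$. Let $\lambda_-$ and $\lambda_+$ be the smallest and the
largest dyadic numbers such that $r(\tau)\le\lambda R(\tau)\le c_0\tau$. On
$I_\tau$, the following functions form a partition of unity:
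\[
\psi_{k,\lambda_-},\qquad
\psi_{k,\lambda}-\psi_{k,\lambda/2}\quad(\lambda_-<\lambda\le\lambda_+),\qquad
1-\sum_k\psi_{k,\lambda_+}.
\]
Their products with $1_{I_\tau}F(u)$ are called the \emph{core},
\emph{shell} and \emph{far sources}.

The far source is carried by one cell, of size $\tau$, velocity $0$ and
weight $1$.

For a shell, let $\rho=\lambda R(\tau)$. Cut $[\tau,2\tau]$ into equal
intervals whose length lies in $[\rho/2,\rho]$, and intersect them with
$[T_0,T]$. For each resulting interval $J$ put $d_J=\int_J\cD_k(\lambda R)$,
adding $\ep^2$ if $J$ has been shortened. By \eqref{flux}, any cut-off
$\theta_0((x-X_k)/(\lambda R))$ with $\theta_0$ supported in $1/4\le|y|\le4$
defines on $J$ a cell of size $\rho$, velocity $\dot X_k(\min J)$ and weight
$d_J$. For fixed $k$ and $\lambda$, Proposition \ref{diss} gives
\begin{equation}\label{sumd}
\sum_\tau\sum_{J\subset I_\tau}d_J\les\ep^2 .
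\end{equation}

For a core cut-off $\theta$ and $I_\tau=[t_1,t_2]$, \eqref{comm} gives
\begin{equation}\label{core}
\begin{gathered}
1_{I_\tau}\theta F(u)=\Gamma-\cL(1_{I_\tau}\theta u),\\
\Gamma=1_{I_\tau}e_\theta\,dt+i(\theta u)(t_1)\boldsymbol\delta_{t_1}
-i(\theta u)(t_2)\boldsymbol\delta_{t_2}.
\end{gathered}
\end{equation}
More generally, a \emph{core measure} for the soliton $k$ on $I_\tau$ is the
sum of a term $G\,dt$ with $r(\tau)\|G\|^2_{L^2_{t,x}}\les1$ and of at most
two Dirac masses bounded in $L^2$, all supported in
$\{t\in I_\tau,\ |x-x_k(t)|\les r(\tau)\}$. By \eqref{flux} and Proposition
\ref{diss}, $\Gamma$ is a core measure.

A \emph{symbol of scale} $N\gtrsim1$ is a function $\sigma$ supported in
$|\xi|\les N$, with $|\partial^n\sigma|\les_n N^{-|n|}$. It is \emph{fast for}
$k$ if $|\xi-\xi_k|\gtrsim N$ on its support. By integration by parts, the
kernel $\mathsf K$ of $\sigma(D)e^{it\Delta}$ satisfies
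\begin{equation}\label{nsp}
|\mathsf K(t,x)|\les_nN^2(NL)^{-n}\quad\text{if}\quad
|x-2t\xi|\ge L\gtrsim N|t|\ \text{ on }\operatorname{supp}\sigma .
\end{equation}

\begin{lem}\label{orth}
Let $\sigma$ be of scale $N$ and fast for $k$, and let $\rho\ge1$. Let $J_i$
be consecutive intervals of equal length $\gtrsim\rho/N$, and let $g_i$ be
supported in $\{t\in J_i,\ |x-x_k(t)|\les\rho\}$. Then the functions
$a_i=\sigma(D)\int e^{-is\Delta}g_i\,ds$ satisfy, for every $n$,
\[
\Big\|\sum_ia_i\Big\|_{L^2}^2\les\sum_i\|a_i\|_{L^2}^2
+(N\rho)^{-n}\sum_i\|g_i\|_{L^1_{t,x}}^2 .
\]
The same statement holds in one space dimension.
\end{lem}

\begin{proof}
Let $(t,x)$ and $(s,y)$ belong to the supports of $g_i$ and $g_{i'}$, with
$|i-i'|$ larger than a suitable constant. By \eqref{traj},
\[
|x-y-2(t-s)\xi|\gtrsim N|t-s|\gtrsim\rho|i-i'|
\]
on the support of $\sigma$. We bound $(a_i,a_{i'})$ by \eqref{nsp} for these
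pairs, and by the Cauchy--Schwarz inequality for the others.
\end{proof}

Apply the lemma on each interval in the definition of $[\cdot]_p$, and use
\eqref{c3} and $\rho^{-2}\les d_J$. If $\sigma$ is fast for $k$, $g$ is a
shell source for $k$, and $\mathcal A$ is any family of its cells, we obtain
\begin{equation}\label{shell}
\Big[\sigma(D)\sum_{J\in\mathcal A}1_Jg\Big]_p\les N^{-8/7}
\Big(\sum_{J\in\mathcal A}d_J^{2p/3}\Big)^{1/p}.
\end{equation}
Since $2p/3>1$, the last factor is at most $(\sum d_J)^{2/3}$. Since
$2/3-1/p\ge1/7$, it is also $O(\sup_{\mathcal A}d_J^{1/7})$. For a core
measure, intervals of length $r(\tau)$ and the first bound in \eqref{dual}
give in the same way
\begin{equation}\label{core2}
[\sigma(D)\Gamma]_2\les1 .
\end{equation}

\subsection{Spreading of the waves emitted by a core}

\begin{lem}\label{spread}
Let $\Gamma$ be a core measure for $k$ on a block $I_{\tau'}$,
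$\tau'\le\tau$. Let $\sigma$ be fast for $k$, of scale $N\le\tau$. For an
interval $I'$, let
\[
w(t)=\sigma(D)\int_{I'}e^{i(t-s)\Delta}\,\Gamma(ds).
\]
\begin{enumerate}
\item[(i)] If $\operatorname{dist}(t,I')\ge L'$ and $B$ is a disc of radius
$l$, then $\|w(t)\|_{L^2(B)}^2\les l\,r(\tau)/L'$.
\item[(ii)] If $\tau^{22/25}\le L'\le\tau$, and $J$ is an interval with
$|J|\le L'\le\operatorname{dist}(J,I')$, then
$\|w\|_{L^4(J\times\R^2)}\les\tau^{-1/4000}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Denote coordinates by upper indices. We can write
\[
\sigma=\sigma_1(\xi)\varsigma_1(\xi^1)+\sigma_2(\xi)\varsigma_2(\xi^2),
\]
where all symbols have scale $N$, and $|\xi^i-\xi_k^i|\gtrsim N$ on the support
of $\varsigma_i$. The kernels of $\sigma_i(D)$ are bounded in $L^1$. By
symmetry, we may thus replace $\sigma$ by $\varsigma_1$. For fixed $t$ and
$x^2$,
\[
w(t,\cdot,x^2)=\varsigma_1(D^1)\int_{I'}e^{i(t-s)\partial_1^2}H(ds),\qquad
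H=\int\frac{e^{i(x^2-y^2)^2/4(t-s)}}{\sqrt{4\pi i(t-s)}}\,
\Gamma(\cdot,y^2)\,dy^2 .
\]
At each time, the $L^2(\R)$ norm of $H$ is at most $C(r(\tau)/L')^{1/2}$ times
the $L^2(\R^2)$ norm of $\Gamma$. Moreover $H$ is supported within
$O(r(\tau'))$ of $x_k^1(s)$. The one-dimensional form of \eqref{core2} gives
$\|w(t,\cdot,x^2)\|_{L^2(\R)}^2\les r(\tau)/L'$. We integrate in $x^2$.

(ii) We use the Whitney argument behind refined Strichartz inequalities
\cite{TVV,BV}. Let $l_*\sim(L')^{1/2}\tau^{1/50}$ be dyadic. For a dyadic
square $\mathsf s$ of side $1/l$, $l\le l_*$, let
$w_{\mathsf s}=1_{\mathsf s}(D)w$ and
$a_{\mathsf s}=\|w_{\mathsf s}\|_{L^2}$. By \eqref{core2},
$\sum a_{\mathsf s}^2\les1$ at each scale. Since
$l\,r(\tau)/L'\les\tau^{-1/50}$, (i) shows that a smooth projection
$\tilde w_{\mathsf s}$ to a neighbourhood of $\mathsf s$ is
$O(\tau^{-1/100}/l)$ on $J\times\R^2$. By Bernstein's inequality and the $L^4$
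boundedness of $1_{\mathsf s}(D)$,
\[
\|w_{\mathsf s}(t)\|_{L^\infty}\les l^{-1/2}\|\tilde w_{\mathsf s}(t)\|_{L^4}
\les\tau^{-1/200}/l,\qquad t\in J .
\]
Write $w^2$ as a sum of products $w_{\mathsf s}w_{\mathsf s'}$ of two kinds.
In the first kind, the squares are non-adjacent and have adjacent parents;
there are $O(\log\tau)$ scales. In the second, they are equal or adjacent, of
side $1/l_*$. At a given scale, the spatial Fourier supports of the products
have bounded overlap.

For the first kind, Tao's bilinear restriction theorem \cite{Tao}, valid for
exponents above $5/3$, gives
$\|w_{\mathsf s}w_{\mathsf s'}\|_{L^{7/4}_{t,x}}\les
l^{2/7}a_{\mathsf s}a_{\mathsf s'}$. With the $L^\infty$ bound, this yields
\[
\|w_{\mathsf s}w_{\mathsf s'}\|_{L^2(J\times\R^2)}^2\les
\tau^{-1/400}(a_{\mathsf s}a_{\mathsf s'})^{7/4}.
\]
For the second kind, Bernstein's inequality bounds the same quantity by
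$L'l_*^{-2}a_{\mathsf s}^2a_{\mathsf s'}^2$. Summing, we get
$\|w^2\|_{L^2(J\times\R^2)}\les\tau^{-1/800}\log\tau$.
\end{proof}

\subsection{High frequencies}

\begin{lem}\label{high}
For every $\gamma>0$ there is $p_1<2$ with the following property. On
$I=[T_0,\min(2\tau,T)]$, for $\theta=1$ or $\theta=\psi_{k,1}$,
\[
[P_N(\theta F(u))]_{p_1}\les N^{-11/10}\qquad\text{if }N\ge\tau^\gamma .
\]
\end{lem}

\begin{proof}
Here $\gamma$ is fixed and $T_0$ is large.

\emph{Step 1.} We claim that, for $N\ge\tau^{\gamma/2}$,
\begin{equation}\label{kato}
\|W(u)e^{it\Delta}P_Na\|_{L^2(I\times\R^2)}\les N^{-1/9}\|a\|_{L^2}.
\end{equation}
On each block $I_{\tau'}\subset I$, cover the plane by the set where the far
cut-off equals $1$, the discs $|x-x_k|\le N^{1/2}$, and the annuli
$\rho/2\le|x-x_k|\le2\rho$ with dyadic $\rho\in[N^{1/2},10c_0\tau']$. There
are $O(\log^2\tau)$ regions in total, so it suffices to get the factor
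$N^{-1/8}$ on each of them.

For the far region we use \eqref{c2}. An annulus, during a time $\rho$, lies
in the set $\{\theta=1\}$ of a cell of weight $1$, so that \eqref{c2} applies.
For a disc, on an interval $J$ of length $N^{-1/2}$, H\"older's and
Strichartz's inequalities give the factor
$|J|^{1/4}\|W(u)\|_{L^\infty L^4}\les N^{-1/8}$. In these last two cases, we
sum over the intervals by duality, applying Lemma \ref{orth} to
$g_i=1_{J_i}W(u)h$ with $h\in L^2_{t,x}$ supported in the region. This proves
\eqref{kato}.

\emph{Step 2.} Let $\nu>0$ be small, $M=N^{1-\nu}\ge\tau^{\gamma/2}$ and
$u'=P_{\le M}u$. Since $u$ is bounded in $L^b$ for $2\le b<\infty$, the chain
rule and Bernstein's inequality give $\|\theta F(u')\|_{H^n}\les M^n$ for
every $n$. Hence $[P_N(\theta F(u'))]_1\les N^{-2}$.

By Jensen's inequality, $W(u')$ is bounded by a constant times an average of
translates of $W(u)$. So $Z=W(u)+W(u')$ also satisfies \eqref{kato}. For
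$g=\theta(F(u)-F(u'))$ we have $|g|\les Z^2|u-u'|$, and thus
\[
[P_Ng]_2\les N^{-1/9}\|Z(u-u')\|_{L^2},\qquad[P_Ng]_1\les\tau .
\]
Given $n$, log-convexity gives
$[\cdot]_{p_1}\le N^{-n}[\cdot]_1+N^{1/9}[\cdot]_2$ if $p_1$ is close enough
to $2$. Take $n=2+2/\gamma$ and set $y_N=\|P_Nu\|_{V^{p_1}}$. We obtain
\begin{equation}\label{iter}
[P_N(\theta F(u))]_{p_1}\les N^{-2}+\sum_{N'>M}(N')^{-1/9}y_{N'},\qquad
y_N\les N^{-1}+[P_NF(u)]_{p_1}.
\end{equation}

Let $i_*=\lceil20+10/\gamma\rceil$ and $\gamma_i=(1-\nu)^{-i}\gamma/2$. Choose
$\nu\le1/100$ such that $\gamma_{i_*}\le\gamma$ and
$(1-\nu)(i/10+1/9)\ge(i+1)/10$ for $i\le i_*$. By induction on $i\le i_*$,
\eqref{iter} gives
\[
[P_N(\theta F(u))]_{p_1}\les N^{-11/10}+\tau N^{-i/10}
\qquad\text{for }N\ge\tau^{\gamma_i},
\]
the case $i=0$ being trivial. The case $i=i_*$ is the lemma.
\end{proof}

\section{Exchange of energy between the solitons}\label{s4}

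We study one soliton, which we label $1$. By Galilean invariance we may assume
that $v_1=0$. Let
\[
\psi=\psi_{1,1},\qquad\Pi(\xi)=1-\chi(\xi/\delta),\qquad
m(\xi)=|\xi|^2\Pi(\xi).
\]
We split $u=w+z$, where
\[
\cL w=-\psi F(u),\qquad\cL z=-(1-\psi)F(u),\qquad
z(T_0)=\sum_{k\ne1}\chi_k\wt Q_k(T_0).
\]
Thus $z$ is the field generated away from the first soliton.

\subsection{The work of the exterior field}\label{s41}

\begin{prop}\label{work}
We have
\[
\Big|\int_{T_0}^T\langle m(D)z,i\psi F(u)\rangle\,dt\Big|\les\ep^{12/5},\qquad
\|\Pi(D)z(T)\|_{L^2(\operatorname{supp}\chi_1(T))}\les\ep^3 .
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Reductions. Write $m=\sum_NN^2\sigma_N$, with
$N\in2^{\mathbb N}\delta$, where $\sigma_N$ has scale $N$ and is supported in
$N\le|\xi|\le4N$. We consider the part of the integral where $t\in I_\tau$.
Let $\gamma\le1/100$ be an absolute constant, fixed in Step 5. By Lemma
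\ref{high}, \eqref{young} and the smoothness of $z(T_0)$, the frequencies
$N\ge\tau^\gamma$ contribute at most
$C\sum_{N\ge\tau^\gamma}N^{2-11/5}\les\tau^{-\gamma/5}$.

Fix $N<\tau^\gamma$ and write $\sigma=\sigma_N$. By Duhamel's formula, we have
to bound $O(\log^3\tau)$ terms
\[
\cB(g,g')=N^2\iint_{s<t}\big(\sigma(D)e^{i(t-s)\Delta}g'(s),g(t)\big)_{L^2}
\,ds\,dt .
\]
The \emph{inner} source $g$ is the core source, or a shell source with
$\lambda\le1$, of the first soliton on $I_\tau$. The \emph{outer} source $g'$
lives on a block $I_{\tau'}$ with $\tau'\le\tau$. It is a shell source of the
first soliton with $\lambda'\ge2$, a far source, or a source attached to a
soliton $k\ne1$. The last class includes the core measures
$\chi_k\wt Q_k\boldsymbol\delta_{T_0}$.

We call the pair \emph{near} if $g'$ is a shell source of the first soliton
and $\tau'\ge\tau/2$. We set $L=\lambda'R(\tau)$ for a near pair, and $L=\tau$
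otherwise. Except for near pairs of shells with $\lambda'/\lambda$ bounded, the
space-time supports of $g$ and $g'$ are at distance $\gtrsim L$. By
\eqref{nsp}, with a small $c>0$,
\begin{equation}\label{delay}
\text{any part of the region }|t-s|\le2L',\quad L'=cL/N,\quad
\text{is then negligible.}
\end{equation}
Note that $L'\ge\tau^{22/25}$.

We replace each core source by the measure $\Gamma$ of \eqref{core}. The
difference is a pairing at equal times of functions with distant supports, so
it is negligible.

Suppose that $g'$ is attached to $k\ne1$. On the supports we have
$|x|\le3\kappa t$ and $|y-v_ks|\le3c_0s$. If $|\xi-\xi_k|\le2\delta$, it
follows that $|x-y-2(t-s)\xi|\ge|v_k|t/2$. By \eqref{nsp}, we may thus
multiply $\sigma$ by $1-\chi((\xi-\xi_k)/\delta)$. In all cases, $\sigma$ is
now fast for the solitons to which $g$ and $g'$ are attached. Writing $\sigma$
as a product of two such symbols, we can use \eqref{shell}, \eqref{core2} or
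\eqref{c3} on each side of \eqref{young}.

\emph{Step 2.} Pairs without a core. Let $\Sigma$ and $\Sigma'$ be the sums
of the weights of the cells of $g$ and $g'$. By \eqref{young} and
\eqref{shell},
\begin{equation}\label{b1}
|\cB(g,g')|\les N^{-2/7}(\Sigma\Sigma')^{2/3}.
\end{equation}
Let $\rho=\lambda R(\tau)$. We claim that also
\begin{equation}\label{b2}
|\cB(g,g')|\les N^3(\rho/L)^{1/112}.
\end{equation}
By \eqref{b1}, we may assume that $L/\rho$ is large. Call a cell \emph{heavy}
if its weight is at least $\mu=(\rho/L)^{1/16}$. Each source has $O(1/\mu)$
heavy cells. By \eqref{shell}, discarding all the other cells changes $\cB$ by
$O(\mu^{1/7})$. For a pair of heavy cells, we use \eqref{delay}, the bound
$\|e^{it\Delta}\|_{L^{4/3}\to L^4}\les|t|^{-1/2}$, and the $L^{4/3}$ bound of
Lemma \ref{cell}. By H\"older's inequality in $s$ and $t$, such a pair
contributes $O(N^2(\rho/L')^{1/4})$. This proves \eqref{b2}.

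If the pair is not near, then $\rho/L\le\tau^{-1/10}$, and \eqref{b2} gains a
power of $\tau$. For near pairs, the geometric mean of \eqref{b1} and
\eqref{b2} with exponents $99/100$ and $1/100$ gives
\[
|\cB(g,g')|\les N^{-1/4}(\lambda/\lambda')^{c}(\Sigma\Sigma')^{3/5}.
\]
We sum over $\tau$ and $\tau'\in\{\tau/2,\tau\}$ by \eqref{sumd}, and then
over $N$ and $\lambda\le1<\lambda'$. All the near pairs of shells together
contribute $O(\ep^{12/5})$.

\emph{Step 3.} Pairs with one core measure $\Gamma$. Now take
$\mu=\tau^{-1/8000}$. By \eqref{core2} and \eqref{shell}, the cells of the
other source that are not heavy contribute $O(N\mu^{1/7})$. A heavy cell has
length $O(L)$. Cut it into $O(N)$ intervals $J$ of length at most $L'$. By
\eqref{delay}, we may discard the part of $\Gamma$ that lies within $L'$ of
$J$. The part which remains, subject to $s<t$, is the restriction of $\Gamma$
to an interval at distance at least $L'$ from $J$. We apply Lemma
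\ref{spread}(ii) and the $L^{4/3}$ bound on the cell. Altogether,
\[
|\cB|\les N\mu^{1/7}+N^3\mu^{-1}\tau^{-1/4000}.
\]

\emph{Step 4.} Pairs of core measures. Here $g'$ is attached to some $k\ne1$,
and $L=\tau$. By \eqref{delay} and Lemma \ref{spread}(i), the terms that
involve a Dirac mass are $O(N^3r(\tau)\tau^{-1/2})=O(N^3\tau^{-1/10})$. It
remains to treat the densities $G$ and $G'$.

Let $c_1=(10+10|v_k|)^{-1}$. If $s\le c_1\delta t$, then
$|x-y|\le\delta t/5$ on the supports, whereas $2(t-s)|\xi|\ge Nt$. So any part
of this region is negligible. Cut the two blocks into $O(N)$ intervals, of
length a small multiple of $L'$. By \eqref{delay}, we only need to consider
products $I\times I'$ of such intervals on which
\[
s\ge c_1\delta t/2,\qquad t-s\sim\Lambda,\qquad
|I|+|I'|\les L'\les\Lambda\les\tau ,
\]
for some number $\Lambda$.

Let $\wt G=\bar\sigma(D)G$. We use the coordinates $x=X_1(t)+a$ and
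$y=X_k(s)+a'$. The part of $\wt G$ where $|a|\ge\kappa\tau$ is negligible. By
the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\|\wt G\|_{L^1_aL^2_t}+\|G'\|_{L^1_{a'}L^2_s}\les r(\tau)^{1/2}.
\end{equation}
For fixed $a$ and $a'$, the free propagator is a constant times the operator
$\mathcal K:L^2(I')\to L^2(I)$ with kernel $e^{i\Phi}/(t-s)$, where
$\Phi=|x-y|^2/4(t-s)$. A computation gives
\[
\partial_s\partial_t\Phi=-\frac{Y\cdot Y'}{2(t-s)^3},
\]
where
\[
Y=x-y-(t-s)\dot X_1(t),\qquad Y'=x-y-(t-s)\dot X_k(s).
\]
By \eqref{traj} and Lemma \ref{locvir}, $Y=-v_ks+O(\kappa t)$ and
$Y'=-v_kt+O(\kappa t)$, with constants independent of $\delta$ and $\kappa$.
Since $\kappa\ll\delta$, we get $Y\cdot Y'\sim\tau^2$. Moreover
$\partial_tY=-(t-s)\ddot X_1$, $\partial_tY'=O(1)$ and
$\int|\ddot X_1|\les1$. Hence
\[
-\partial_s\partial_t\Phi\sim\tau^2\Lambda^{-3},\qquad
\int_I|\partial_s\partial_t^2\Phi|\,dt\les\tau^2\Lambda^{-3}.
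\]
One integration by parts in $t$ bounds the kernel of
$\mathcal K^*\mathcal K$ by
\[
C\min\Big(\frac1\Lambda,\ \frac{\Lambda}{\tau^2|s-s'|}\Big).
\]
By Schur's test, $\|\mathcal K\|^2\les\tau^{-1}\log\tau$. With \eqref{L1}, and
after summing over the products $I\times I'$, we find
$|\cB|\les N^4\tau^{-1/10}\log\tau$.

\emph{Step 5.} Conclusion. Apart from the near pairs of shells, every term is
$O(N^4\tau^{-c_2})$, where $c_2>0$ is absolute and independent of $\gamma$.
Take $\gamma=\min(c_2/8,1/100)$. The sum of these terms over the pairs, over
$N<\tau^\gamma$ and over $\tau$ is then $O(T_0^{-c_2/4})$. This proves the
first estimate.

For the second, we test against $a\in L^2$ of norm one, supported in
$\operatorname{supp}\chi_1(T)$. Then $a\boldsymbol\delta_T$ is an inner core
measure on the last block. Steps 1, 3 and 4 apply to it, with $\Pi$ in place
of $m$. For $N\ge\tau^\gamma$, Lemma \ref{high} gives
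$\|P_Nz(T)\|_{L^2}\les N^{-11/10}$. All the terms gain a power of $T$.
\end{proof}

\subsection{Almost monotonicity of the energy of a soliton}

From here on, $C$ and the implicit constants are independent of $\delta$ and
$\kappa$, whereas $C_\delta$ may depend on both. We write $\mathfrak e$ for
any quantity of the form $C(\alpha\ep+\delta\ep^2)+C_\delta\ep^{7/3}$.

Let $U=\psi u$, $\xi_*(t)=\dot X_1(t)/2=O(\ep)$ and
$n_t(\xi)=|\xi-\xi_*(t)|^2-m(\xi)$. We define
\[
\cE(t)=\langle m(D)w,w\rangle+\langle n_t(D)U,U\rangle-\int\psi\,\cF(u).
\]
This is the energy near the soliton in its rest frame, together with the energy
of the fast waves that it has emitted.

\begin{lem}\label{mono}
We have $\cE(T)\le\cE(T_0)+\mathfrak e$.
\end{lem}

\begin{proof}
Write $F=F(u)$. Since $F\in L^1_{\rm loc}H^1$ and $n_t$ has order one, we may
differentiate:
\begin{align*}
\dot\cE={}&2\langle m(D)w+n_t(D)U-|D|^2u,\,i\psi F\rangle
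-2\langle n_t(D)U,ie_\psi\rangle\\
&-2\dot\xi_*\cdot\langle(D-\xi_*)U,U\rangle-\int\partial_t\psi\,\cF(u).
\end{align*}
We insert $|\xi|^2=m+n_t+2\xi_*\cdot\xi-|\xi_*|^2$ and get
\begin{align*}
\dot\cE={}&-2\langle m(D)z,i\psi F\rangle
-2\dot\xi_*\cdot\langle(D-\xi_*)U,U\rangle
-\int(\partial_t\psi+\dot X_1\cdot\nabla\psi)\cF(u)\\
&-2\langle n_t(D)U,ie_\psi\rangle
-2\langle n_t(D)((1-\psi)u),i\psi F\rangle .
\end{align*}
We bound the time integrals of these five terms.

The first is treated in Proposition \ref{work}. The second gives $O(\ep^3)$,
because $\langle(D-\xi_*)U,U\rangle=O(\ep)$ and $\int|\dot\xi_*|\les\ep^2$.
For the third, Lemma \ref{box} gives
\begin{equation}\label{wall}
\int_{T_0}^T\frac1R\int_{\Omega(R/5)}W(u)^4\les\sum_\tau\tau R(\tau)^{-2}
\les\ep^3 .
\end{equation}

For the fourth term, observe that $n_t=|\xi-\xi_*|^2$ for $|\xi|\le\delta$,
and $n_t=|\xi_*|^2-2\xi_*\cdot\xi$ for $|\xi|\ge2\delta$. Hence
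$n_t=\tilde n_t\cdot(\xi-\xi_*)$, where $\tilde n_t$ is a smooth symbol of
order zero with $|\tilde n_t|\le C\delta$. The kernel of $\tilde n_t(D)$
decays rapidly, and $e_\psi$ is supported in $R\le|x-X_1|\le2R$. Up to a
negligible error, the term is therefore at most
\[
C\delta\,\|\nabla_1U\|_{L^2(|x-X_1|\ge R/2)}\|e_\psi\|_{L^2}
\le C\delta\,\cD_1(R),
\]
by \eqref{flux}. Its integral is at most $C\delta\ep^2$.

For the last term, take a cut-off $\varpi$ of $y=(x-X_1)/R$, equal to $1$ for
$1/2\le|y|\le3$ and supported in $1/4\le|y|\le4$. Up to a negligible error, we
have to bound $\langle n_t(D)b,ig\rangle$, where $b=\varpi(1-\psi)u$ and
$g=\varpi\psi F$. We use the cells $J$ with $k=1$ and $\lambda=1$.

If $n_t$ is replaced by a real affine symbol with bounded coefficients, the
pairing is $O(R^{-1}\int_{\Omega(R/5)}W(u)^4)$. Indeed, $\bar uF$ is real and
$2\operatorname{Re}\bar F\nabla u=\nabla\cF(u)$, so that an integration by
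parts puts the derivative on the cut-offs. By \eqref{wall}, we may therefore
replace $n_t$ on $J$ by $n_{\min J}$. In the frame of the cell, this symbol
$n$ vanishes to second order at $0$, and $|n|\les|\xi|$. The symbol $n\chi$ is
a sum of products of two $C_c^\infty$ symbols vanishing at $0$. By \eqref{c1}
and $L^4$--$L^{4/3}$ duality, it contributes at most $C_\delta\ep^2d_J$. By
\eqref{c4}, \eqref{c3} and \eqref{young}, $n(1-\chi)$ contributes at most
\[
C_\delta\sum_{M\ge1/2}M\cdot d_J^{1/2}M^{-s_0}\cdot d_J^{2/3}M^{-8/7}
\le C_\delta d_J^{7/6}.
\]
By \eqref{sumd}, the sum over all the cells is at most $C_\delta\ep^{7/3}$.
\end{proof}

\begin{lem}\label{mass}
We have $\cM_1(T)-\cM_1(T_0)\ge-\mathfrak e$.
\end{lem}

\begin{proof}
At time $T_0$, we have $w-U=(1-\psi)\eta$ up to an exponentially small term.
Also $\|\eta\|_{H^1}+|\xi_*|\les\alpha+\ep^3$, and $m(D)Q_1$ is a Schwartz
function. Hence $\cE(T_0)\le E(U(T_0))+\mathfrak e$. Since $S_1'(Q_1)=0$,
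Lemma \ref{mono} gives
\begin{equation}\label{up}
\cE(T)\le S_1(Q_1)-\omega_1\cM_1(T_0)+\mathfrak e .
\end{equation}

We now work at time $T$. We have $|\xi_*|\les\alpha+\ep^2$ and
$\langle DU,U\rangle=O(\ep)$. Let $\wt U=(1-\Pi(D))U+\Pi(D)w$. Since
$0\le\Pi\le1$, convexity on the Fourier side gives
\[
\|\nabla\wt U\|_{L^2}^2\le\langle m(D)w,w\rangle
+\langle(|D|^2-m(D))U,U\rangle\le\cE(T)+\int\psi\,\cF(u)+\mathfrak e .
\]
On the support of $\chi_1$, we have $\wt U-u=\Pi(D)((1-\psi)u-z)$. By
Proposition \ref{work}, the $L^2$ norm of this function there is at most
$C_\delta\ep^3$. So $U_*=\chi_1\wt U$ satisfies
$\|U_*-\chi_1u\|_{L^2}\le C_\delta\ep^3$ and
\[
\|\nabla U_*\|_{L^2}^2=\int\chi_1^2|\nabla\wt U|^2
-\int\chi_1\Delta\chi_1|\wt U|^2\le\cE(T)+\int\psi\,\cF(u)+\mathfrak e .
\]
By \eqref{up}, $\|\nabla U_*\|_{L^2}^2\le\|\nabla Q_1\|_{L^2}^2+C\ep$. As
$\|U_*-\wt Q_1\|_{L^2}\les\ep$ and $\Delta Q_1\in L^2$, expanding the square
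gives $\|U_*-\wt Q_1\|_{H^1}^2\les\ep$. Thus \eqref{H} applies to $U_*$.

Finally, $\int\cF(U_*)$ and $\cM(U_*)$ differ from $\int\psi\cF(u)$ and
$\cM_1(T)$ by at most $C_\delta\ep^3$, and
$|\cM_1(T)-\cM(Q_1)|\les\alpha+\ep^2$. We conclude that
\[
S_1(Q_1)-\mathfrak e\le S_1(U_*)\le\cE(T)+\omega_1\cM_1(T)+\mathfrak e .
\]
Together with \eqref{up}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{boot} (Bootstrap)}

Lemma \ref{mass} applies to each soliton, and with any $t\in(T_0,T]$ in place
of $T$. So $\cM_j(t)-\cM_j(T_0)\ge-\mathfrak e$ for all $j$ and $t$. By
conservation of mass,
\[
\sum_j\big(\cM_j(t)-\cM_j(T_0)\big)\le\cM(u)-\sum_j\cM_j(T_0)
\les\alpha^2+\ep^3 .
\]
Hence $\mathfrak m\le\mathfrak e$. Since $\alpha\le\ep/A$, Lemma \ref{coer}
now gives
\[
\sup_{[T_0,T]}\|\eta\|_{H^1}^2+\mathfrak m\le
\Big(\frac CA+C\delta+C_\delta\ep^{1/3}\Big)\ep^2 .
\]
We choose $A$ large and $\delta$ small, then $\kappa$, and finally $\alpha_0$,
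so that the right-hand side is at most $\ep^2/4$. This proves Proposition
\ref{boot}, and with it Theorem \ref{main}.\qed

\end{document}
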